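\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{propose}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\dr}{\mathrm{dR}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\NS}{\operatorname{NS}}
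\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Prob}{\operatorname{Prob}}
\renewcommand{\bar}{\overline}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}
\title[Motivic periods in twist one]{Motivic periods in twist one and holomorphic sections of abelian schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an algebraicity criterion for Kummer classes of holomorphic sections of abelian schemes. It implies that, on a smooth projective variety over the algebraic numbers, a rational Betti class of degree two and twist one is a divisor class as soon as it is fixed by an open subgroup of the Galois group in one $\ell$-adic realization. Taking as an input the period orbit theorem recently announced by OpenAI, we deduce the period conjecture for motivic cohomology in twists $0$ and $1$, for all schemes and all degrees. This contains the Grothendieck period conjecture for divisors. It also gives the conjecture in all degrees and twists for proper surfaces and smooth projective threefolds. The $p$-adic estimate that we need is proved in an appendix.
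\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Let $X$ be a separated scheme of finite type over $\bar\Q\subset\C$. Write $H^{p,q}_\varpi(X)$ for the group of classes in $H^p(X_\an,\Z(q))$ which the comparison isomorphism takes into the $\bar\Q$-vector space $H^p_\dr(X)$. Andreatta, Barbieri-Viale and Bertapelle \cite{ABB} define a period regulator
$$r^{p,q}_\varpi\colon H^{p,q}(X)\to H^{p,q}_\varpi(X)$$
on \'etale motivic cohomology and conjecture that it is onto. They prove this for $p\leq 1$, by means of 1-motives. The next case is $(p,q)=(2,1)$ with $X$ smooth and projective, where the conjecture reads
\begin{equation}\tag{$*$}\label{star}
H^2_\dr(X)\cap H^2(X_\an,\Q(1))=\NS(X)_\Q .
\end{equation}
This is the Grothendieck period conjecture for divisors, singled out by Bost \cite{Bo2}. It holds for abelian varieties and K3 surfaces, among other cases which reduce to algebraic groups (see \cite{Bo2} and \cite{BC}, and \cite{KSV} and \cite{Ji} for other degrees).

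The aim of this paper is to treat the twist $q=1$ for arbitrary $X$ and $p$. The argument has two halves. The first goes from periods to Galois representations, and we quote it: by the period orbit theorem of OpenAI \cite{OA} (see Theorem \ref{orbit}), a class on the left of \eqref{star} is fixed by an open subgroup of the Galois group in $2$-adic cohomology. The second half goes from there to divisors, and we prove it without using \cite{OA}:
\begin{quote}
{\it For $X$ smooth and projective over $\bar\Q$, a class in $H^2(X_\an,\Q(1))$ which is fixed in some $H^2_\et(X,\Q_\ell(1))$ by an open subgroup of the Galois group lies in $\NS(X)_\Q$}
\end{quote}
(see Theorem \ref{div}). For abelian varieties this follows from Faltings' theorem \cite{Fa}, and for many varieties with $h^{2,0}=1$ from \cite{Mo}. Here no relation between $H^2(X)$ and abelian motives is assumed.

Putting the two halves together, we show that {\it $r^{p,q}_\varpi$ is surjective for every $X$, every $p$ and $q=0,1$} (see Theorem \ref{main}). In particular \eqref{star} holds. The conjecture of \cite{ABB} follows in all degrees and twists for curves, proper surfaces and smooth projective threefolds (see Corollary \ref{small}).

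Let us describe the proof of Theorem \ref{div}. As in the method of Poincar\'e and Lefschetz, we fibre a surface over $\PP^1$. A rational class which is not known to be a Hodge class need not give a normal function on $\PP^1$. It still gives a holomorphic section $s$ of the Jacobian fibration over $\C$. Dividing $s$ by $N=\ell^\nu$ we obtain algebraic torsors $Y_N$. Each of them has a holomorphic section which behaves like a compact curve of small degree on a disc whose radius tends to infinity with $N$. By Galois invariance this happens at a fixed proportion of the complex embeddings.

We know no algebraic point on this section, so the usual auxiliary functions cannot be anchored there. Instead we form Wronskians at all points of one fibre of $Y_N$ at once. They have bounded normalized height (Proposition \ref{height}) and are very small near the section (Proposition \ref{hole}). If the class is not algebraic, they have no common zero (Proposition \ref{sesh}). These three facts contradict the product formula (Proposition \ref{liouville}).

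Several ideas are borrowed. Torsors of growing order were used for the Tate conjecture by Artin and Swinnerton-Dyer \cite{ASD}. The general shape of the argument is that of the transcendence proofs of the isogeny theorem \cite{MW} and of the slope method \cite{Bo1}. Proposition \ref{liouville} is a criterion with multiplicities in the spirit of Laurent and Roy \cite{LR}. Appendix \ref{app} rests on the rigidity of universal covers of formal groups \cite{SW} (compare \cite{He}).

Two limitations should be stated. First, all our results on periods depend on \cite{OA}, a very recent preprint which we know only through the statements quoted in \cite{Is}, \cite{Wa} and \cite{Xi}. That work contains more than we use: \cite[Input 4.2]{Xi} quotes, for certain systems, a form of it in terms of Mumford--Tate groups. It may therefore give another route to Theorems \ref{div} and \ref{main}, and we claim no priority over it. Second, our method produces only divisors, and it says nothing about the Hodge and Bloch--Beilinson type statements which the conjecture contains for $q\geq2$.

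\section{Periods: the conjecture and the Galois action}
Throughout, $k=\bar\Q\subset\C$, and a scheme is a separated scheme of finite type over $k$ unless another base is named. We call an $\ell$-adic cohomology class \emph{potentially invariant} if it is fixed by $\Gal(k/K)$ for a model of the data over some number field $K\subset k$.

\subsection{The period conjecture}
We say that the period conjecture holds for $(X,p,q)$ if $r_\varpi^{p,q}$ is surjective. A \emph{de Rham--Betti structure} consists of a finite dimensional $k$-vector space, a finite dimensional $\Q$-vector space, and an isomorphism between their complexifications. A \emph{de Rham--Betti class} is a vector of the second space which corresponds to a vector of the first. Thus $H^{p,q}_\varpi(X)_\Q$ is the space of de Rham--Betti classes of $H^p(X)(q)$.

Let $H^p_{(1)}(X)\subset H^p(X_\an,\Q(1))$ be the largest mixed Hodge substructure whose types are among $(0,0)$, $(0,-1)$, $(-1,0)$, $(-1,-1)$. We need the following facts from \cite{ABB}.

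\begin{propose}\label{abb}
{\rm (i)} The map $r^{p,q}_\varpi$ is surjective if and only if $r^{p,q}_\varpi\otimes\Q$ is.

{\rm (ii)} The image of $r^{p,1}_\varpi\otimes\Q$ is $H^{p,1}_\varpi(X)_\Q\cap H^p_{(1)}(X)$.
\end{propose}
\begin{proof}
Part (i) is \cite[Lemma 1.4.3]{ABB}. By \cite[Cor. 15.3.1]{BVK} and \cite[Lemma 3.2.2]{ABB}, the realization of the $p$th Picard 1-motive of $X$ is a de Rham--Betti substructure of $H^p(X)(1)$ with Betti part $H^p_{(1)}(X)$. Its de Rham--Betti classes are those of $H^p(X)(1)$ which lie in this Betti part. By \cite[Prop. 3.2.7]{ABB} they form the image of $r^{p,1}_\varpi\otimes\Q$.
\end{proof}

\subsection{The period orbit theorem}
Let $X$ be smooth and projective over a number field $K\subset k$ and let $q\in\Z$. Put $H_B=H^p(X_\an,\Q(q))$. Let $\Pi$ be the matrix of the comparison map $H^p_\dr(X)\otimes_K\C\to H_B\otimes\C$, in a $K$-basis and a $\Q$-basis. Let $G_2$ be the Zariski closure of the image of $\Gal(k/K)$ in $\mathrm{GL}(H_B\otimes\Q_2)$. The following is part of \cite[Thm. 7.3]{OA}, in the form given in \cite[\S 8]{Is}.

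\begin{thm}[OpenAI]\label{orbit}
The identity component of $G_2$ is $G\otimes\Q_2$ for a $\Q$-subgroup $G\subset\mathrm{GL}(H_B)$. Every polynomial over $k$ which vanishes at $\Pi$ vanishes at $g\Pi$ for all $g\in G(\C)$.
\end{thm}

We use it only through the next corollary, and only in \S\S\ref{weights}--\ref{smalldim}.

\begin{cor}\label{inv}
Every de Rham--Betti class $\alpha\in H_B$ is potentially invariant in $H_B\otimes\Q_2$. In particular $\alpha=0$ if $p\neq2q$.
\end{cor}
\begin{proof}
We have $\Pi\omega=\alpha$ for a vector $\omega$ with algebraic coordinates. These are linear equations over $k$ in the entries of $\Pi$. Hence $g\alpha=g\Pi\omega=\alpha$ for $g\in G(\C)$. The last assertion follows from the purity of Frobenius eigenvalues \cite{De1}.
\end{proof}

\section{Holomorphic sections: an algebraicity criterion}
Let $A\to\PP^1$ be a smooth quasi-projective commutative group scheme over $k$, with connected fibres of dimension $g\geq1$. We assume that the fibres $A_0$ and $A_\infty$ are abelian varieties and that the geometric generic fibre is a simple abelian variety. Let $U\subset\Aff^1$ be an open set containing $0$ over which $A$ is an abelian scheme, and let $o$ be the origin of $A_0$.

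We denote by $z$ the coordinate on $\Aff^1$ and by $w=(w_1,\dots,w_g)$ linear coordinates on the vector bundle $\Lie A$ over $\Aff^1$. We put $|w|=\max|w_i|$ and write $dw$ for the corresponding invariant relative $g$-form.

\subsection{Kummer classes and torsors}
Let $\Lambda$ be the kernel of $\exp\colon\Lie A\to A$ on $U_\an$. A holomorphic section $s$ of $A$ over $U_\an$ has a \emph{Kummer class} $\partial s\in H^1(U_\an,\Lambda)$. Its reduction modulo $N$ is the class of the $A[N]$-torsor $\{x:Nx=s\}$. Recall that $H^1(U_\an,\Lambda)\otimes\Z_\ell=H^1_\et(U,T_\ell A)$.

\begin{thm}\label{crit}
Let $s$ be a holomorphic section of $A$ over $\C=\Aff^1_\an$. Assume that $\partial s$ is potentially invariant in $H^1_\et(U,V_\ell A)$ for some prime $\ell$. Then a positive multiple of $\partial s$ lies in $\partial A(U)$.
\end{thm}

The proof occupies this section. After replacing $s$ by a multiple, we fix a number field $K\subset k$ over which the data are defined and such that $\Gal(k/K)$ fixes $\partial s\in H^1_\et(U,T_\ell A)$. For a place $v$ of $K$ let $\C_v$ be the completed algebraic closure of $K_v$. An embedding \emph{above $v$} is a $K$-embedding of $k$, or of a subfield, into $\C_v$. An embedding into $\C$ is \emph{distinguished} if it restricts to the inclusion on $K$.

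From now on $N$ is a power of $\ell$. Let $C_N\to U$ be the algebraic $A[N]$-torsor of class $-\partial s$, and let $Y=Y_N$ be the induced $A_U$-torsor. It comes with a finite \'etale map
$$\pi\colon Y\to A_U,\qquad \pi(y+x)=\pi(y)+Nx,\qquad \pi^{-1}(0)=C_N.$$
A section $s'$ of $A$, over any base, lifts through $\pi$ exactly when its Kummer class modulo $N$ is that of $s$. A lift identifies $Y$ with $A$, and $\pi$ with $x\mapsto Nx+s'$. Let $d_N$ be the least degree of a closed point of the generic fibre of $Y$ over $k(z)$.

\begin{lemma}\label{lifts}
After replacing $s$ by a positive multiple, the following hold.

{\rm (i)} For all $N$ and all distinguished $\sigma$, the section $s$ lifts to a holomorphic section of $Y_\sigma$ over $U_\an$.

{\rm (ii)} For each place $v$ there are a radius $\rho_v\leq1$ and an analytic section $s_v$ of $A$ over the disc $|z|<\rho_v$ in $U_{\C_v}$ which lifts to $Y_\sigma$ for all $N$ and all $\sigma$ above $v$. For almost all $v$ we have $\rho_v=1$ and $s_v=0$.

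{\rm (iii)} If $d_N$ does not tend to infinity, the conclusion of Theorem \ref{crit} holds.
\end{lemma}
\begin{proof}
The conjugates of $C_N$ over $K$ are isomorphic to $C_N$. This gives (i), and shows that in (ii) it is enough to treat one $\sigma$ for each $v$.

For $v\mid\ell$, part (ii) is Theorem \ref{local}. For the other places take $s_v=0$. We need a disc on which all the $C_N$ are trivial. If $v$ is archimedean, any disc in $U$ will do. If $v$ is finite, take a disc on which $A[\ell]$ is constant; for almost all $v$ the open unit disc has this property. Then $C_N$ is split by a Galois cover whose group is an $\ell$-group. By Kummer theory a disc over $\C_v$ has no non-trivial connected cover of this kind.

For (iii), suppose that $d_N\leq d$ for infinitely many $N$. Then $d!$ kills the class of $Y_N$ at the generic point, hence in $H^1_\et(U,A)$ by properness. By the Kummer sequence, the image of $d!\,\partial s$ in the finitely generated group $H^1(U_\an,\Lambda)/\partial A(U)$ is divisible by all powers of $\ell$. It is therefore torsion.
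\end{proof}

We assume henceforth that $d_N\to\infty$ and look for a contradiction.

\subsection{Line bundles and metrics}
Embed $A$ in a projective space $\PP$. Let $\bar A$ be the closure of the image of $A\to\PP\times\PP\times\PP^1$, $x\mapsto(x,-x,z(x))$, and let $M=\cO(1,1,1)$. Then $M$ is very ample, $M|_A$ is symmetric, and $\bar A_U=A_U$. The degree $b$ of $M$ on the zero section is positive. Put $L=M(-b)$, where twists are pulled back from $\PP^1$, and trivialize $L$ along the zero section. We make these choices over $K$.

On $A\times_{\PP^1}A$, with projections $x$ and $x'$, there is a unique isomorphism
\begin{equation}\label{cube}
(Nx+x')^*L\;\cong\;x^*L^{N^2-N}\otimes(x+x')^*L^{N}\otimes x'^*L^{1-N}
\end{equation}
compatible with the trivializations along the zero section. Indeed, the two sides agree on the generic fibre by the theorem of the cube. All fibres are integral, so they differ by a bundle from $\PP^1$, and the zero section shows that this bundle is trivial.

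At each place we give $M$ and $\cO_{\PP^1}(1)$ the metrics defined by the maximum of the homogeneous coordinates. This yields a metric $\|\cdot\|$ on $L$. On the abelian fibres $L$ also has its canonical metric $\|\cdot\|^\can$, given by Tate's limit, for which \eqref{cube} is an isometry. The ratio of the two metrics is bounded above and below over any closed disc above which $A$ is abelian. For almost all $v$ they coincide over $|z|<1$.

Let $\epsilon\leq1/9$ be a negative power of $\ell$, to be chosen in Proposition \ref{sesh}. We only consider $N$ with $\epsilon N^2\geq b$. Let $\pi\colon\bar Y\to\bar A$ be the normalization of $\bar A$ in $Y$, and put
$$\cL=\pi^*L(\epsilon N^2)=\pi^*M(\epsilon N^2-b),$$
with the induced metrics. This bundle is ample.

\begin{lemma}\label{span}
Fix $N$. There are a number field $K'\supset K$ and constants $c_\sigma\geq1$, indexed by the embeddings of $K'$ above the places of $K$ and almost all equal to $1$, with the following property. For every $a\geq1$, the space $H^0(\bar Y,\cL^a)$ is spanned by a finite set $\Xi_a$ of sections defined over $K'$ and satisfying $\sup\|\xi\|_\sigma\leq c_\sigma$ for all $\sigma$.
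\end{lemma}
\begin{proof}
The coordinate monomials generating $M(\epsilon N^2-b)$ have norm at most $1$ everywhere, and they define a finite map from $\bar Y$ to a projective space. Hence $\bigoplus_aH^0(\bar Y,\cL^a)$ is a finite module over the ring that they generate. Multiply finitely many homogeneous generators of this module by monomials.
\end{proof}

\subsection{Seshadri constants}
We first show that $\cL$ is locally positive at every point of the fibre $Y_0$. This part is purely geometric.

Put $F=k(z)$. Embed $\bar F$ in the field of Puiseux series, with valuation $\operatorname{ord}$ such that $\operatorname{ord}z=1$. For $y\in Y_0(k)$ and $P\in Y(\bar F)$ specializing to $y$, put
$$\delta_y(P)=\min\{\operatorname{ord}u(P):u\in\mathfrak m_{Y,y}\}\in(0,1].$$
Put $\delta_y(P)=0$ if $P$ does not specialize to $y$. The multiplicity at $y$ of the closure of $P$ is the sum of $\delta_y$ over the conjugates of $P$ over $F$.

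Define $\delta=\delta_o$ on $A(\bar F)$ in the same way. For $0<\theta\leq1$, the set $\{\delta\geq\theta\}$ is the kernel of reduction modulo $z^\theta$. So it is a subgroup, and it contains $P-P'$ whenever $\delta_y(P),\delta_y(P')\geq\theta$.

For $Q\in A(\bar F)$ let $h(Q)\geq0$ be the degree of $M$ on the closure of $Q$ in $\bar A$, divided by $[F(Q):F]$. Let $\hat h$ be the associated N\'eron--Tate height. It is a non-negative quadratic form, and $|h-\hat h|\leq c_0$ for some constant $c_0$.

\begin{lemma}\label{conc}
For each $m\geq1$ there is a closed subset $Z_m\subsetneq A_F$ such that, for $Q\in A(\bar F)$ outside $Z_m$, the mean of $\delta$ over the conjugates of $Q$ is at most $2m\hat h(Q)+2c_0/m$.
\end{lemma}
\begin{proof}
Normalize $\bar A$ in the cover $[m]\colon A_U\to A_U$. The pull-back $M_m$ of $M$ is ample and has top self-intersection at least $m^{2g}\geq m^{g+1}$. By counting dimensions, some power $M_m^a$ has a non-zero section vanishing at $o$ to order at least $am/2$. Let $Z_m$ be its zero set in $A_F$. For the closure $C$ of a point $Q\notin Z_m$ we get
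$$\tfrac m2\mult_oC\leq M_m\cdot C=[F(Q):F]\,h(mQ)\leq[F(Q):F]\,(m^2\hat h(Q)+c_0).\qedhere$$
\end{proof}

\begin{lemma}\label{random}
Let $Z\subsetneq A_{\bar F}$ be closed. Let $P_1,\dots,P_g$ be independent and uniformly distributed in a set $\Sigma\subset A(\bar F)$ with $d$ elements. Then $\Prob(x+P_1+\dots+P_g\in Z)$ tends to $0$ as $d\to\infty$, uniformly in $\Sigma$ and in $x\in A(\bar F)$.
\end{lemma}
\begin{proof}
By the degree of a closed set we mean the sum of the $M$-degrees of its components. It is invariant under translation. We show by induction on $j\leq g$ that
$$\Prob(P_1+\dots+P_j\in Z)\leq\eta_{j,e}(d),\qquad \eta_{j,e}(d)\to0,$$
for all $Z$ of dimension less than $j$ and degree at most $e$. For $j=0$ the set $Z$ is empty.

For $j\geq1$ we may assume $Z$ irreducible. Its stabilizer $\bigcap_{x\in Z}(Z-x)$ is finite, because $A_{\bar F}$ is simple. It is cut out by forms of degree at most $e$, so its order is bounded by a number $e'$ depending only on $e$. If $P-P'$ is not in the stabilizer, then $(Z-P)\cap(Z-P')$ has dimension less than $j-1$ and degree at most $e^2$. Put $S=P_1+\dots+P_{j-1}$ and let $P_j'$ be an independent copy of $P_j$. By Cauchy--Schwarz,
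$$\Prob(S+P_j\in Z)^2\leq\Prob\bigl(S\in(Z-P_j)\cap(Z-P_j')\bigr)\leq e'/d+\eta_{j-1,e^2}(d).\qedhere$$
\end{proof}

\begin{propose}\label{sesh}
One can choose $\epsilon$ so that, for all large $N$,
$$\cL\cdot C\geq9\epsilon N^2\mult_yC$$
for every $y\in Y_0(k)$ and every integral curve $C\subset\bar Y$ through $y$.
\end{propose}
\begin{proof}
Put $\theta=1/20$. Choose $m$, and then $\epsilon$, such that
\begin{equation}\label{choice}
72g^2m\epsilon+2c_0/m<\tfrac12\theta^{2g+1}.
\end{equation}
A point of $\pi^{-1}(o)$ identifies $Y_0$ with $A_0$ and $\cL|_{Y_0}$ with $M^{N^2}|_{A_0}$. Since $M$ is very ample and $9\epsilon\leq1$, this settles the case $C\subset Y_0$.

Otherwise $C$ is the closure of a point $P\in Y(\bar F)$ of degree $d\geq d_N$, and
$$\cL\cdot C=d\,\bigl(h(\pi P)+\epsilon N^2-b\bigr).$$
Suppose that the inequality fails, and that $\epsilon N^2\geq10\max(b,c_0)$. Since $h\geq0$ we get $\mult_yC>d/10$. Hence a proportion at least $\theta$ of the conjugates of $P$ have $\delta_y\geq\theta$. Since $\mult_yC\leq d$ we also get $\hat h(\pi P)\leq9\epsilon N^2$.

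Choose $2g$ conjugates $P_i,P_i'$ of $P$ independently and uniformly, and put $Q=\sum_{i=1}^g(P_i-P_i')\in A(\bar F)$. Then $\delta(Q)\geq\theta$ with probability at least $\theta^{2g}$. From $N(P_i-P_i')=\pi P_i-\pi P_i'$ we obtain $\hat h(Q)\leq36g^2\epsilon$. By Lemma \ref{random}, applied with the $P_i'$ fixed, $\Prob(Q\in Z_m)\leq\frac12\theta^{2g}$ once $d_N$ is large.

So the expectation of $\delta(Q)\,1_{Q\notin Z_m}$ is at least $\frac12\theta^{2g+1}$. On the other hand, the distribution of $Q$ is invariant under $\Gal(\bar F/F)$. By Lemma \ref{conc} this expectation is at most $72g^2m\epsilon+2c_0/m$. This contradicts \eqref{choice}.
\end{proof}

We fix such an $\epsilon$ for the rest of the section.

\subsection{Wronskians}
For $a\geq1$ put
$$n=aN^2,\qquad T=8\epsilon n,\qquad r=\binom{T+g+1}{g+1},\qquad D=nr.$$
Note that $T\leq n$. Let $N$ be large. By Proposition \ref{sesh} and Demailly's description of Seshadri constants \cite[Thm. 5.1.17]{La}, for each $y\in Y_0$ there is an $a$ such that $\cL^a$ generates jets of order $T$ at $y$. This condition is open in $y$, and it persists when $a$ is replaced by a multiple. Hence it holds on all of $Y_0$ when $a$ is sufficiently divisible. We only consider such $a$.

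The bundle of $T$-jets of $\cL^a$ on $Y$ has rank $r$. Its determinant is $\cL^{ar}$ tensored with a power of the canonical bundle, which we trivialize by $dz\wedge dw$. Identify $Y_0$ with $A_0$ by a point of $\pi^{-1}(o)$, enlarging $K'$ if needed. Then $\cL|_{Y_0}=[N]^*L_0=L_0^{N^2}$, where $L_0=L|_{A_0}$. For $\xi_1,\dots,\xi_r\in\Xi_a$, the exterior product of their jets along $Y_0$ is therefore a section
$$W(\xi_1,\dots,\xi_r)\in H^0(A_{0,K'},L_0^D).$$
Let $\mathcal W$ be the set of these \emph{Wronskians}. By the choice of $a$, they have no common zero.

The norm of a Wronskian at $y$ can be computed in any chart of $Y$ at $y$ whose Jacobian with respect to $dz\wedge dw$ has absolute value $1$ there, and in any trivialization $\tau$ of $\cL$. It is $\|\tau(y)\|^{ar}$ times the absolute value of the $r\times r$ determinant of Taylor coefficients of the functions $\xi_i/\tau^a$. Passing from the metric of $\cL^{ar}$ to that of $L_0^D$ changes this by a factor $\exp O(D)$, uniformly in $N$, and not at all for almost all $v$.

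For a finite set $\mathcal W$ of sections over $K'$ we put
$$H(\mathcal W)=\sum_{v'}\frac{[K'_{v'}:\Q_{v'}]}{[K':\Q]}\log^+\max_{W\in\mathcal W}\sup\|W\|_{v'},$$
where $v'$ runs over the places of $K'$ and the absolute values extend the usual ones of $\Q$.

\begin{propose}\label{height}
There is a constant $C$, independent of $N$, such that $H(\mathcal W)\leq CD$ when $a$ is large in terms of $N$.
\end{propose}
\begin{proof}
After shrinking finitely many of the radii $\rho_v$, we have the following charts. For each $y\in A_0(\C_v)$ there is an analytic map $\phi$ from the polydisc $|z|,|w|<\rho_v$ to $A$, compatible with $z$, such that $\phi(0)=y$ and the Jacobian at $0$ has absolute value $1$. Moreover, the pull-backs of $L$ by $\phi$, $\phi+s_v$ and $s_v$ are trivialized by homogeneous coordinates of norm between $1/2$ and $1$, and of norm $1$ if $v$ is finite.

Indeed, for a given $v$ this follows from the implicit function theorem, uniformly in $y$ because $A_0$ is proper. For almost all $v$ the data extend to an abelian scheme over $\cO_{K_v}[[z]]$ on which $dw$ is a generator, and we take the residue polydisc of $y$. None of this depends on $N$.

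Let $\sigma$ be above $v$. By Lemma \ref{lifts}(ii) we identify $Y_\sigma$ with $A$ over the disc, so that $\pi(x)=Nx+s_v$. By \eqref{cube}, $\phi^*\cL$ has a trivialization $\tau$ with $\bigl|\log\|\tau\|\bigr|\leq C_vN^2$. Here $C_v$ depends only on $v$, and is $0$ for almost all $v$. For $\xi\in\Xi_a$, Cauchy's inequalities bound the Taylor coefficients of $\xi/\tau^a$ of order at most $T$ by $c_\sigma\exp(C_vn)\rho_v^{-n}$. Hence
$$\log\sup\|W\|_\sigma\leq C_v'D+r\log c_\sigma,$$
with an extra term $\log r!$ if $v$ is archimedean. Again $C_v'$ depends only on $v$, and is $0$ for almost all $v$. For fixed $N$, the terms other than $C'_vD$ contribute $o(D)$ as $a\to\infty$.
\end{proof}

\subsection{The distinguished embeddings}
We now use the fact that $s$ is defined on the whole of $\C$. No bound on its growth is required.

\begin{lemma}\label{triv}
There are $e\geq1$, $R_0\geq1$ and $\rho>0$ with the following properties. The set $U_\an$ contains all $z\in\C$ with $|z|\geq R_0$. On a neighbourhood of
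$$\cR=\{(z,w)\in\C^{1+g}:|w|\leq\rho\max(1,|z|)^{-e}\}$$
the bundle $\exp^*L$ has a holomorphic trivialization $\tau_0$ such that $\log\|\tau_0\|^\can$ is bounded on $\cR\cap\{|z|\geq R_0\}$.
\end{lemma}
\begin{proof}
Choose a trivialization $\tau'$ of $\exp^*L$ on $\C^{1+g}$. Choose another one, $\tau''$, on a polydisc in the total space of $\Lie A$ centred at the origin of the fibre at $\infty$. Multiplying them by functions of $z$, we may assume that both agree with the given trivialization along the zero section.

On a set $\{R_1<|z|<R_2,\ |w|<\rho_1\}$ where both are defined, we then have $\tau'/\tau''=\exp u$ with $u$ holomorphic. Split the Laurent series of $u$ in $z$ as $u_++u_-$, where $u_+$ is holomorphic for $|z|<R_2$ and $u_-$ is holomorphic for $R_1<|z|\leq\infty$. The sections $\tau'\exp(-u_+)$ and $\tau''\exp(u_-)$ glue to a section $\tau_0$.

Let $e$ bound the order of the pole of the transition matrix of $\Lie A$ at $\infty$. For large $R_0$ and small $\rho$, the section $\tau_0$ is defined near $\cR$, and $\cR\cap\{|z|\geq R_0\}$ is relatively compact in the domain of $\tau''$. The bound follows.
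\end{proof}

For $y\in A_0(\C)$ put $B(y,t)=y+\exp\{|w|\leq t\}$.

\begin{propose}\label{hole}
There is $\beta\in(0,1]$ with the following property. Let $t>0$ be small, let $N$ be large in terms of $t$, and let $a$ be large in terms of $N$. Then for each distinguished $\sigma$ there is $y_\sigma\in A_0(\C)$ such that
$$\|W\|_\sigma\leq t^{\beta D}\quad\text{on }B(y_\sigma,t),\quad\text{for all }W\in\mathcal W.$$
\end{propose}
\begin{proof}
Write $t=\frac12\rho R^{-e}$ with $R\geq R_0$. In this proof $c$ denotes constants independent of $R$, $N$, $a$ and $\sigma$.

Let $\tilde s$ be the lift of $s$ given by Lemma \ref{lifts}(i). Put $y_\sigma=\tilde s(0)$ and $\Phi(z,w)=\tilde s(z)+\exp w$ for $z\in U_\an$. The composite $\pi\Phi=N\exp w+s$ extends to a holomorphic map $\C^{1+g}\to A_\an$. Fix trivializations $\tau_1$ of $(\exp w+s)^*L$ on $\C^{1+g}$ and $\tau_2$ of $s^*L$ on $\C$; they do not depend on $N$. By \eqref{cube},
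$$\tau=\tau_0^{N^2-N}\tau_1^N\tau_2^{1-N}$$
trivializes $(\pi\Phi)^*L$ near $\cR$. The factors involving $s$ have exponents $O(N)$. So on $\cR\cap\{|z|=R\}$ Lemma \ref{triv} gives
$$\bigl|\log\|\tau\|\bigr|\leq cN^2+c(R)N,$$
with a constant $c(R)$ depending on $R$. For $N\geq c(R)$ the last term is absorbed in the first. The same bound holds for $|z|=R_0$ and for $z=0$.

For $\xi\in\Xi_a$ write $\Phi^*\xi=f\tau^a$, using the usual trivialization of $\cO(1)$ on $\Aff^1$. The norm of $\xi$ is bounded, so $f$ is locally bounded near the fibres outside $U$ and extends holomorphically across them. The maximum principle in $z$ gives
$$|f|\leq c_\sigma\exp(cn)R^{\epsilon n}\quad\text{for }|z|\leq R,\ |w|\leq\rho R^{-e},$$
and likewise with $R_0$ in place of $R$. Let $f_{i,j}$, for $i\in\mathbb N$ and $j\in\mathbb N^g$, be the Taylor coefficients of $f$ at a point $(0,w)$ with $|w|\leq t$. For $i+|j|\leq T$, Cauchy's inequalities on the two polydiscs give
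$$|f_{i,j}|\leq c_\sigma\exp(cn)\min\bigl(1,R^{\epsilon n-i+e|j|}\bigr).$$

If $i\geq T/2$ and $|j|\leq T/8e$, the exponent of $R$ is at most $-T/4=-2\epsilon n$. At least $\gamma r$ of the $r$ indices are of this kind, where $\gamma>0$ depends only on $g$ and $e$. The Jacobian of $\Phi$ is $1$. So for $a$ large we obtain, on $B(y_\sigma,t)$,
$$\log\|W\|_\sigma\leq(c-2\gamma\epsilon\log R)D.$$
For small $t$ this gives the assertion with $\beta=\gamma\epsilon/e$.
\end{proof}

\subsection{A Liouville inequality}
The last ingredient concerns only the abelian variety $A_0$ over $K$ and the very ample bundle $L_0$.

\begin{propose}\label{liouville}
Let $C>0$ and $\beta\in(0,1]$. There are $t_0>0$ and $D_0$ such that the following is impossible for $t<t_0$ and $D\geq D_0$: a finite set $\mathcal W\subset H^0(A_{0,K'},L_0^D)$, over some number field $K'\supset K$, has no common zero and satisfies $H(\mathcal W)\leq CD$, and for each distinguished $\sigma$ all its members have norm at most $t^{\beta D}$ on some ball $B(y_\sigma,t)$.
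\end{propose}
\begin{proof}
Put $D'=(g+2)D$, $E=H^0(A_{0,K'},L_0^{D'})$ and $\mu=\dim E$. Take $g+1$ linear combinations of the members of $\mathcal W$ with no common zero. Their Koszul complex, tensored with $L_0^{D'}$, is exact. Its terms are sums of positive powers of $L_0$, which have no higher cohomology. So it stays exact on global sections. For large $D$ the monomials in the homogeneous coordinates span $H^0(L_0^{D'-D})$. Hence $E$ has a basis $u_1,\dots,u_\mu$ in which each $u_i$ is a monomial times a member of $\mathcal W$.

Fix over $K$ local coordinates at $o$ and a homogeneous coordinate not vanishing there. Let $\lambda_J(u)$ be the resulting Taylor coefficients of $u\in E$. A non-zero $u$ vanishes at $o$ to order $O(D)$. So we can choose $\mu$ multi-indices $J$, with $|J|=O(D)$, such that
$$\Delta=\det\bigl(\lambda_J(u_i)\bigr)\neq0.$$
By Cauchy's inequalities, $|\lambda_J(u)|\leq\exp(c_vD)\sup\|u\|$ at each embedding above $v$, with $c_v=0$ for almost all $v$. Since $\log\mu=O(\log D)$, after increasing the archimedean $c_v$ we get
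\begin{equation}\label{trivial}
\mu^{-1}\log|\Delta|_\sigma\leq c_vD+\log^+\max_W\sup\|W\|_\sigma .
\end{equation}

Now let $\sigma$ be distinguished. After a unitary change of the homogeneous coordinates $x_i$, we may assume that $y_\sigma=(1:0:\dots:0)$ and that the tangent space of $A_0$ there is $x_i=0$ for $i>g$. Then $x_1/x_0,\dots,x_g/x_0$ are local coordinates. By compactness, their polydisc of radius $c_1t$ lies in $B(y_\sigma,t)$, with $c_1>0$ independent of $y_\sigma$ and of small $t$.

Let $u_i''\in E_\sigma$ be $x_0^{D'}$ times the Taylor polynomial of $u_i/x_0^{D'}$ of degree $\lfloor\beta D/2\rfloor$ in these coordinates. Cauchy's inequalities give
$$\sup\|u_i''\|\leq\exp(c_2D)\,t^{\beta D/2}.$$
The differences $u_i'=u_i-u_i''$ lie in the space of sections vanishing at $y_\sigma$ to order greater than $\beta D/2$. Its codimension is
$$\mu'=\binom{\lfloor\beta D/2\rfloor+g}{g}\geq\gamma'\mu,$$
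where $\gamma'>0$ depends only on $\beta$ and $(A_0,L_0)$. Expand $\Delta$ multilinearly in the $u_i=u_i'+u_i''$. Every non-zero term contains at least $\mu'$ of the $u_i''$. So, after increasing $c_v$, we may subtract $\frac12\gamma'\beta D\log(1/t)$ from the right side of \eqref{trivial}.

The distinguished embeddings form a proportion $1/[K:\Q]$ of the complex embeddings of $K'$. The product formula for $\Delta$ gives
$$\frac{\gamma'\beta}{2[K:\Q]}\log\frac1t\leq C+c_3,$$
where $c_3$ is independent of $K'$, $D$ and $t$. This bounds $t$ from below.
\end{proof}

\subsection{Proof of Theorem \ref{crit}}
By Lemma \ref{lifts}(iii) it is enough to contradict $d_N\to\infty$. We have fixed $\epsilon$ by Proposition \ref{sesh}. Propositions \ref{height} and \ref{hole} provide $C$ and $\beta$, and Proposition \ref{liouville} then provides $t_0$. Choose a small $t<t_0$, then $N$ large, and then $a$ large and sufficiently divisible. The set $\mathcal W$ of Wronskians has all the properties that Proposition \ref{liouville} excludes. \qed

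\section{The period conjecture: description of the invariants in twist one}

\subsection{Divisors}
The following theorem does not use Theorem \ref{orbit}.

\begin{thm}\label{div}
Let $X$ be smooth and projective over $k$ and let $\alpha\in H^2(X_\an,\Q(1))$. If $\alpha$ is potentially invariant in $H^2_\et(X,\Q_\ell(1))$ for some prime $\ell$, then $\alpha\in\NS(X)_\Q$.
\end{thm}
\begin{proof}
By the Lefschetz $(1,1)$-theorem it is enough to show that $\alpha$ is a Hodge class. By the hyperplane theorem we may assume that $X$ is a connected surface. Blowing up, we may assume that there is a Lefschetz fibration $f\colon X\to\PP^1$ with a section, smooth over $0$ and $\infty$. Let $U\subset\Aff^1$ be the set of regular values.

Subtract from $\alpha$ a rational combination of the section and of components of fibres, and multiply by an integer. In this way we may assume that $\alpha$ is integral and has degree zero on every component of every fibre.

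Put $X^\circ=f^{-1}(\C)\subset X_\an$. Since $\C$ is Stein and the fibres are curves, $H^2(X^\circ,\cO)=0$. So $\alpha|_{X^\circ}$ is the Chern class of a holomorphic line bundle. This bundle defines a holomorphic section $s$ over $\C$ of the semi-abelian scheme $J=\Pic^0_{X/\PP^1}$. As $U$ is affine, the Leray spectral sequence identifies $H^1(U_\an,R^1f_*\Z(1))$ with the group of classes in $H^2(X_{U,\an},\Z(1))$ of degree zero on the fibres. Under this identification, Chern classes correspond to Kummer classes, up to a universal sign. The same spectral sequence in \'etale cohomology is Galois equivariant. Hence $\partial s$ is potentially invariant in $H^1_\et(U,V_\ell J)$.

The generic fibre of $J$ is isogenous to a product $A_\eta\times P$, where $P$ is a constant abelian variety and $A_\eta$ corresponds to the vanishing cohomology. The monodromy group on the latter is Zariski dense in the symplectic group \cite[Thm. 5.10]{De1}. So $A_\eta$ is zero or geometrically simple. Let $A\to\PP^1$ be the identity component of its N\'eron model. We get a homomorphism $J\to A\times P$ which is an isogeny over $U$. Let $(s_A,s_P)$ be the image of $s$.

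The map $s_P\colon\C\to P_\an$ lifts to $\Lie P$, so $\partial s_P=0$. By Theorem \ref{crit}, a multiple of $\partial s_A$ lies in $\partial A(U)$. Hence a multiple of $\partial s$ lies in $\partial J(U)$. A point of $J(U)$ gives a line bundle on $X_U$, which extends to $X$. So a multiple of $\alpha$ differs from a divisor class by a class which vanishes on $X_U$. Such a class is a combination of components of the remaining fibres.
\end{proof}

\subsection{Weights}\label{weights}
From here on we use Theorem \ref{orbit}. Let $W$ be the weight filtration of $H^p(X)$, indexed before twisting.

\begin{lemma}\label{graded}
Let $X$ be any scheme. The structure $\gr^W_wH^p(X)(q)$ has no non-zero de Rham--Betti class if $w\neq2q$. The de Rham--Betti classes of $\gr^W_2H^p(X)(1)$ are Hodge classes.
\end{lemma}
\begin{proof}
Take a smooth proper hypercovering of $X$ with a normal crossing compactification. The weight spectral sequence presents $\gr^W_wH^p(X)$ as the cohomology of a complex whose terms are sums of objects $H^{w-2j}(Z)(-j)$, with $Z$ smooth and projective and $j\geq0$. The differentials are given by algebraic correspondences. This holds compatibly in Betti and de Rham cohomology (see \cite[\S 8]{De2} and \cite[\S 10.2]{HM}).

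Andr\'e's category of pure motives over $k$ is semisimple \cite{An}. So this cohomology is a direct summand of the corresponding term, both as a de Rham--Betti structure and as a Hodge structure. We are reduced to the structures $H^{w-2j}(Z)(q-j)$. The first assertion follows from Corollary \ref{inv}. For the second, only $H^0(Z)$ and $H^2(Z)(1)$ occur, and we apply Corollary \ref{inv} and Theorem \ref{div} with $\ell=2$.
\end{proof}

\begin{propose}\label{vanish}
For any scheme $X$, the space $H^{p,q}_\varpi(X)_\Q$ lies in $W_{2q}H^p(X)(q)$ and injects into $\gr^W_{2q}H^p(X)(q)$. It is zero, and the period conjecture holds for $(X,p,q)$, in each of the following cases:

{\rm (i)} $q>\min(p,\dim X)$;

{\rm (ii)} $X$ is smooth and $p>2q$;

{\rm (iii)} $X$ is proper and $p<2q$.
\end{propose}
\begin{proof}
Let $\alpha\neq0$ be a de Rham--Betti class and let $w$ be minimal with $\alpha\in W_w$. Its image in $\gr^W_w$ is a non-zero de Rham--Betti class, so $w=2q$ by Lemma \ref{graded}. By \cite[Thm. 8.2.4]{De2}, the weights of $H^p(X)$ are at most $2\min(p,\dim X)$. They are at least $p$ if $X$ is smooth and at most $p$ if $X$ is proper. We conclude by Proposition \ref{abb}(i).
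\end{proof}

\subsection{The twists $q=0$ and $q=1$}

\begin{thm}\label{main}
For every scheme $X$ over $\bar\Q$ and every $p$, the period regulators $r^{p,0}_\varpi$ and $r^{p,1}_\varpi$ are surjective. In particular \eqref{star} holds for every smooth projective $X$.
\end{thm}
\begin{proof}
Let $\alpha\in H^{p,1}_\varpi(X)_\Q$. By Proposition \ref{vanish} and Lemma \ref{graded}, it lies in $W_2$ and its image in $\gr^W_2$ is a Hodge class. Hence $\Q\alpha+W_1H^p(X)(1)$ is a mixed Hodge substructure. The types of $W_1H^p(X)$ are among $(0,0)$, $(0,1)$, $(1,0)$, so this substructure is contained in $H^p_{(1)}(X)$. Now Proposition \ref{abb} shows that $r^{p,1}_\varpi$ is surjective.

For $q=0$, use $M(X\times\PP^1)=M(X)\oplus M(X)(1)[2]$. By cancellation, $r^{p,0}_\varpi$ for $X$ is a direct summand of $r^{p+2,1}_\varpi$ for $X\times\PP^1$ (compare \cite[Prop. 1.3.1]{ABB}).
\end{proof}

\subsection{Schemes of small dimension}\label{smalldim}

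\begin{cor}\label{small}
The period conjecture holds for $(X,2d-2,d-1)$ if $X$ is smooth and projective of pure dimension $d$. It holds for all $p$ and $q$ if $X$ has dimension at most $1$, or is proper of dimension at most $2$, or is smooth and projective of dimension at most $3$.
\end{cor}
\begin{proof}
For $d\geq2$, the hard Lefschetz isomorphism $H^2(X)(1)\to H^{2d-2}(X)(d-1)$ is an isomorphism of de Rham--Betti structures and preserves algebraic classes. So the first assertion follows from Theorem \ref{main} and Proposition \ref{abb}(i).

For the second, Theorem \ref{main}, Proposition \ref{vanish} and the first assertion leave only the top degree $(p,q)=(2d,d)$ for $X$ proper of dimension $d$. Here $H^{2d}(X_\an,\Q(d))$ is spanned by the classes of smooth points of the $d$-dimensional components. These classes come from the Gysin maps $M(X)\to\Z(d)[2d]$.
\end{proof}

\begin{remark}
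The first cases not covered are $(p,q)=(2,2)$ and $(3,2)$ for open surfaces, and $(4,2)$ for smooth projective fourfolds. They ask for symbols in $K_2$, for rational equivalences of zero-cycles, and for cycles of codimension two, respectively.
\end{remark}

\appendix
\section{Invariant classes are locally Kummer classes}\label{app}
In this appendix $p$ is a prime and $C=\C_p$. An $A[p^\nu]$-torsor is in general trivial only on a $p$-adic disc whose radius tends to zero as $\nu$ grows. Such a loss would destroy Proposition \ref{height}. We show that for a Galois invariant class the induced $A$-torsors are trivial on a fixed disc. The reason is that every obstruction lies in a space with Tate twist $-1$.

\subsection{Cohomology of discs}
Let $F$ be a finite extension of the completed maximal unramified extension of $\Q_p$. Let $\cO$ be its ring of integers and $I=\Gal(\bar F/F)$. Let $D_j$ be the disc $|z|\leq|p|^j$ over $C$. We write $R_j$ for its ring of functions and $R_j^0$ for the ideal of functions vanishing at $0$. Cohomology is pro-\'etale.

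Call a vector in a $\Q_p[I]$-module \emph{unipotent} if a power of the augmentation ideal kills it. By Tate's theorem $C(-1)^I=0$ \cite{Ta}. Looking at coefficients, we see that $R_j(-1)$ has no non-zero unipotent vector.

By \cite[Prop. 3.23]{Sc} there are $I$-equivariant isomorphisms
\begin{equation}\label{hato}
H^0(D_j,\hat\cO)=R_j,\qquad H^1(D_j,\hat\cO)=R_j(-1)\,dz.
\end{equation}
By Kummer theory, $H^1(D_j,\Z_p(1))$ is the $p$-adic completion of the group of units $u\in R_j^\times$ with $u(0)=1$. Such a unit satisfies $|u-1|\leq|p|^2$ on $D_{j+2}$, where $\log$ and $\exp$ are inverse to each other. So the restriction map factors equivariantly as
\begin{equation}\label{logexp}
H^1(D_j,\Q_p(1))\xrightarrow{\ \log\ }R^0_{j+2}\xrightarrow{\ \kappa\ }H^1(D_{j+2},\Q_p(1)),
\end{equation}
where $\kappa(u)=p^{-m}\partial\exp(p^mu)$ for large $m$.

\subsection{Abelian schemes}

\begin{thm}\label{local}
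Let $A$ be an abelian scheme over an open set $U\ni0$ of the affine line over a finite extension of $\Q_p$. Let $c\in H^1_\et(U_{\bar\Q_p},T_pA)$ be fixed by an open subgroup of inertia. Then there are a closed disc $D\ni0$ over $C$, an integer $m\geq1$ and a section $s\in A(D)$ such that $mc|_D=\partial s$ in $H^1(D,T_pA)$.
\end{thm}
\begin{proof}
It is enough to prove this with $V_pA$ in place of $T_pA$. We may enlarge $F$ and shrink the disc freely.

\emph{Step 1: a model.} The assertion passes to direct factors. By Zarhin's trick we may therefore assume that $A$ is principally polarized. On a small disc, $A$ has a full level structure of some level at least $3$ and prime to $p$. The point $A_0$ extends to an $\cO$-point of a projective toroidal compactification of the moduli space, which carries a semi-abelian scheme \cite[Chaps. IV and V]{FC}. In an affine chart around this point, the moduli map is given by convergent series with integral constant terms.

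After rescaling $z$, we thus obtain a semi-abelian model of $A$ over $\cO[[z]]$, abelian over $\cO[[z]][1/p]$. Let $\sF$ be its formal group and $\sF_0$ the fibre of $\sF$ at $z=0$. They have finite height. The ring $\cO[[z]]$ is complete and strictly henselian. So $V_pA/V_p\sF$ is an extension of two constant local systems with trivial action of $I$: one comes from the period lattice, and the other from the \'etale quotient of the $p$-divisible group of the Raynaud extension \cite[III.7]{FC}.

\emph{Step 2: reduction to $\sF$.} Let $0\to V'\to V\to Q\to0$ be an exact sequence of local systems, with $Q$ constant and $I$ acting trivially on $Q$. Let $c\in H^1(D_j,V)$ be unipotent. The logarithm of its image in $H^1(D_j,Q)$ is a unipotent vector of $Q\otimes R^0_{j+2}(-1)$, hence zero. By \eqref{logexp}, $c|_{D_{j+2}}$ lifts to $H^1(D_{j+2},V')$. Any lift is unipotent, since the kernel of $H^1(V')\to H^1(V)$ is a quotient of $Q$. Applying this twice, we may assume that $c$ is a unipotent vector of $H^1(D_j,V_p\sF)$, with $j\geq1$.

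\emph{Step 3: the universal cover.} Let $\tilde\sF$ be the sheaf whose value on an affinoid perfectoid $(S,S^+)$ is $\varprojlim_{[p]}\sF(S^{\circ\circ})$. Multiplication by $p$ is finite \'etale on the generic fibre of $\sF$. So the logarithm of the first component gives an exact sequence of sheaves of $\Q_p$-vector spaces
\begin{equation}\label{univ}
0\to V_p\sF\to\tilde\sF\to\Lie\sF\otimes\hat\cO\to0.
\end{equation}
It is enough to show that the image $\tilde c$ of $c$ in $H^1(D_j,\tilde\sF)$ vanishes on $D_{j+2}$. For then $c$ is there the boundary of some $w\in\Lie\sF\otimes R_{j+2}$, and we take $s=\exp(p^iw)$ with $i$ large.

The universal cover depends only on the reduction of the formal group modulo $p$ \cite[Prop. 3.1.3]{SW}. On $D_j$ we have $\sF\equiv\sF_0$ modulo $p$. So there is an $I$-equivariant isomorphism $\tilde\sF\cong\tilde\sF_0$, and we may study $\tilde c$ by means of the sequence \eqref{univ} for $\sF_0$.

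\emph{Step 4: the constant case.} Put $V_0=V_p\sF_0$ and $\mathfrak t=\Lie\sF_0\otimes F$, and let $\partial_0$ be the boundary map of \eqref{univ} for $\sF_0$. By \eqref{hato}, the unipotent vector $\tilde c$ maps to zero in $\mathfrak t\otimes H^1(D_j,\hat\cO)$. So it lies in the submodule
$$\mathcal Q=H^1(D_j,V_0)/\partial_0(\mathfrak t\otimes R_j).$$
Let $\sF_0^\vee$ be the dual $p$-divisible group. Tate's exact sequence \cite[\S 4]{Ta} reads
$$0\to\mathfrak t\otimes C\to V_0(-1)\otimes C\to\omega\otimes C(-1)\to0,$$
where $\omega$ is an $F$-vector space with trivial action of $I$. Here $V_0(-1)$ is dual to $V_p\sF_0^\vee$, we have $T_p\sF_0^\vee=\Hom(\sF_{0,\cO_C},\hat\G_m)$, and the first map sends $w$ to $(\chi\mapsto d\chi(w))$.

Each $\chi$ maps the sequence \eqref{univ} for $\sF_0$ to that for $\hat\G_m$, whose boundary map is $\kappa$. Hence $\partial_0$ agrees with $\kappa$ on $\mathfrak t\otimes R^0_i\subset V_0(-1)\otimes R^0_i$, for every $i$. It vanishes on constants, since $C$ is algebraically closed. The map $\log$ of \eqref{logexp} therefore induces an equivariant map
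$$\mathcal Q\to\omega\otimes R^0_{j+2}(-1),$$
which must kill $\tilde c$. So if $c_0\in H^1(D_j,V_0)$ represents $\tilde c$, then $w_0=\log c_0$ lies in $\mathfrak t\otimes R^0_{j+2}$. By \eqref{logexp} we get $c_0|_{D_{j+2}}=\kappa(w_0)=\partial_0w_0$. Thus $\tilde c$ vanishes on $D_{j+2}$.
\end{proof}

\end{document}
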